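\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\s}{{\mathfrak s}}
\newcommand{\z}{{\mathfrak z}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\hor}{{\rm hor}}
\newcommand{\rel}{{\rm rel}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\DF}{\operatorname{DF}}
\new\renewcommand{\phi}{\varphi}
\newcommand{\ka}{K\"ahler }
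\newcommand{\ke}{K\"ahler-Einstein }

\title[Optimal symplectic connections]{On Optimal Symplectic Connections and Polystable Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove the conjecture of Dervan and Sektnan that a family of polarized manifolds of constant scalar curvature, for instance a family of Fano \ke manifolds, admits an optimal symplectic connection if and only if it is polystable. We show that both conditions are decided by the slope polystability of a single vector bundle on the base and the vanishing of a single linear form. As an application, we determine when the total space of such a family over a curve of genus at least two carries constant scalar curvature \ka metrics in the adiabatic classes, provided its automorphism group is discrete.
\end{abstract}

\maketitle

\section{Introduction}

Canonical metrics on the fibers of a holomorphic family produce geometric structures on its base, such as the Weil-Petersson metric and the $L^2$ metrics on the direct image bundles. For manifolds of general type the fiber metrics are unique, and so are these structures. For Fano manifolds, and more generally for manifolds with constant scalar curvature \ka (cscK) metrics, the fiber metrics are unique only up to automorphisms. Cao, Sun, Yau and Zhang \cite{csyz} proved that all fibers in the Kuranishi family of a Fano \ke manifold are K\"ahler-Einstein exactly when the dimension of the automorphism group does not jump. They also observed that the $L^2$ metrics, unlike the Weil-Petersson metric, depend on how the \ke metrics are chosen along the family. One would like to know whether there is a best choice.

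The model case is a projective bundle $\PP(E)$. Here a choice of fiberwise \ke metrics is a Hermitian metric on $E$ up to scale, the best choice is the Hermitian-Einstein metric, and it exists if and only if $E$ is polystable \cite{uy,ko}. For general families, Dervan and Sektnan \cite{ds1} found the equation that selects the best choice, and called its solutions \emph{optimal symplectic connections}. In \cite{ds2} they defined the polystability of a fibration and conjectured that it is equivalent to the existence of a solution. This is the analogue for families of the Yau-Tian-Donaldson conjecture. We prove it here.

Throughout the paper, $\pi:X\to B$ is a smooth morphism of complex projective manifolds with connected fibers $X_b$ of dimension $m\geq1$. We put $n=\dim B\geq 1$ and $N=m+n$. Let $L$ be an ample line bundle on $B$, let $\omega_B\in c_1(L)$ be any \ka metric, and let $H$ be a $\pi$-ample line bundle. We denote by $\mathfrak h_b$ the Lie algebra of holomorphic vector fields on $X_b$ which lift to $H_b$. As in \cite{ds1,ds2}, we assume:
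\begin{enumerate}
\item[(A1)] each $X_b$ admits a cscK metric in $c_1(H_b)$;
\item[(A2)] $\dim \mathfrak h_b$ does not depend on $b$.
\end{enumerate}

We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. A smooth metric $e^{-\phi}$ on $H$ is \emph{admissible} if $\omega=dd^c\phi$ restricts to a cscK metric on each fiber. Then $\omega$ defines a horizontal distribution, and $\beta_\hor$ denotes the horizontal part of a $(1,1)$-form $\beta$. Let $\rho$ be the curvature of the metric $\omega^m$ on $K_{X/B}^{-1}$, let $\Lambda$ be the trace with respect to $\omega_B$, and let $\Delta=-\tr_{\omega|_{X_b}}dd^c$ be the fiberwise Laplacian. The metric $\phi$ is an \emph{optimal symplectic connection} if
\begin{equation}\label{theta}
\Theta=\Lambda\rho_\hor+\Delta(\Lambda\omega_\hor)
\end{equation}
is $L^2$-orthogonal, on each fiber, to all holomorphy potentials of mean zero.

A \emph{degeneration} of the fibration is a normal projective variety $\XX\to B\times\PP^1$ together with the following data: a $\C^*$-action covering the standard action on $\PP^1$ and the trivial one on $B$; a linearized $\Q$-line bundle $\HH$ which is ample over $B\times\PP^1$; and an equivariant identification with $(X,H)\times(\PP^1\setminus\{0\})$ away from the central fiber $\XX_0$. For large $j$, the class $\HH_j=\HH+jL$ makes $\XX$ a test configuration of $(X,H+jL)$. If $\hat S_j$ is the average scalar curvature of $(X,H+jL)$, its Donaldson-Futaki invariant is
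\begin{equation}\label{df}
\DF_j=K_{\XX/\PP^1}\cdot\HH_j^N+\frac{\hat S_j}{N+1}\HH_j^{N+1}=j^nW_0+j^{n-1}W_1+O(j^{n-2}).
\end{equation}
We call an open set $U\subset B$ \emph{big} if its complement has codimension at least two. The fibration is \emph{semistable} if for every degeneration $W_0\geq0$, and $W_1\geq0$ whenever $W_0=0$. It is \emph{polystable} if, moreover, $W_0=W_1=0$ forces $\XX$ to be a product over some big open set $U$. This means that $\XX|_U$ comes from a fiberwise $\C^*$-action on $(X_U,H^k)$ for some $k$.

The Lie algebras $\mathfrak h_b$ are reductive and form a vector bundle $\s\oplus\z$ on $B$, where $\s$ is the semisimple part and $\z$ is the center. For $\zeta\in H^0(B,\z)$, the Futaki invariant of $\zeta$ on $(X,H+jL)$ is of order $j^{n-1}$. Its leading coefficient defines a linear form $\FF$ on $H^0(B,\z)$; see \eqref{defF}. Our main result is the following.

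\begin{theorem}\label{main}
Assume {\rm (A1)} and {\rm (A2)}. Then the following statements are equivalent:
\begin{enumerate}
\item The fibration admits an optimal symplectic connection with respect to $\omega_B$.

\smallskip
\item The fibration is polystable.

\smallskip
\item The vector bundle $\s$ is slope polystable with respect to $L$, and $\FF=0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The equivalence of (1) and (2) is the conjecture of \cite{ds2}. Dervan and Sektnan proved there that (1) implies semistability, and Hallam \cite{ha} obtained polystability with respect to a restricted class of degenerations. Uniqueness of solutions up to automorphisms was proved in \cite{ds3,ha}. The equation was identified with the Hermitian Yang-Mills equation for projective bundles in \cite{ds1}, and for isotrivial fibrations by McCarthy \cite{mc}. Hattori \cite{hat} studied a variant of the stability condition. Ortu \cite{or} extended the equation to semistable fibers, a case we do not consider.
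\end{remark}

\begin{remark}
The complex structure of the fibers may vary arbitrarily in Theorem \ref{main}, so there need not be a principal bundle from which $X$ is built. The main point of the existence proof is that this variation enters only the central part of the equation, and that part is linear. The remaining part is solved by the theorem of Uhlenbeck and Yau \cite{uy}. In particular, if the $\mathfrak h_b$ are abelian and $H^0(B,\z)=0$, a solution always exists.
\end{remark}

\begin{remark}
If the $\mathfrak h_b$ are semisimple, the optimal symplectic connections are exactly the admissible metrics for which the mean curvature of the $L^2$ metric on $\pi_*H^k$ commutes with the fiberwise automorphisms (Corollary \ref{l2}). For $H=K_{X/B}^{-1}$ these are the $L^2$ metrics studied in \cite{csyz}.
\end{remark}

Optimal symplectic connections were introduced in order to construct cscK metrics on the total space. Over a curve, we obtain a necessary and sufficient condition. It extends to arbitrary cscK fibers the corresponding result for projective bundles; see \cite{acgt} and the references there.

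\begin{theorem}\label{total}
Assume {\rm (A1)} and {\rm (A2)}. Suppose that $B$ is a curve of genus at least two and that $H^0(B,\s\oplus\z)=0$. If $\s$ is polystable, then $c_1(H+jL)$ contains a cscK metric for all large $j$. If $\s$ is not polystable, then for all large $j$ it contains none.
\end{theorem}

The paper is organized as follows. Section \ref{aut} describes the admissible metrics in terms of the automorphism groups of the fibers. In Section \ref{exist} we split the equation and prove that (1) and (3) are equivalent. In Section \ref{group} we compute $W_1$ for the degenerations defined by these groups, and show that (2) implies (3). Section \ref{poly} treats arbitrary degenerations and completes the proof of Theorem \ref{main}. The key step there is a strict inequality obtained from ramified covers of the base. Theorem \ref{total} is proved in the last section.

\section{Automorphisms and Admissible Metrics}\label{aut}

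None of the statements above changes if $H$ is replaced by a power. We therefore assume that $H$ is relatively very ample, that its positive powers have no higher direct images, and that $V=\pi_*H$ generates $\bigoplus_k\pi_*H^k$.

Let $G_b\subset GL(V_b)$ be the identity component of the group of automorphisms of the line bundle $H_b\to X_b$ covering automorphisms of $X_b$. It acts on metrics by $|e|_{g^*\phi}=|ge|_\phi$. We use two known facts. The stabilizer of a metric on $H_b$ with cscK curvature is a maximal compact subgroup of $G_b$, with complexification $G_b$ (Matsushima-Lichnerowicz). All such metrics form a single $G_b$-orbit \cite{bb}. The Lie algebras of the $G_b$ form a subbundle
\[
\g=\s\oplus\z\oplus\mathcal O_B\cdot{\rm id}\subset{\rm End}\,V,
\]
where we identify $\z$ with the traceless part of the center.

\begin{lemma}\label{const}
Let $b_0\in B$ and $G=G_{b_0}$. On a ball $U$ around $b_0$ there is a holomorphic frame of $V$ in which $G_b=G$ for all $b$. Thus $G$ acts holomorphically on $(X_U,H)$ over $U$.
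\end{lemma}

\begin{proof}
By (A2) and \cite[VI$_B$, 4.4], the $G_b$ are the fibers of a smooth group scheme over $B$. The higher cohomology of the reductive group $G$ vanishes. Hence the identity of $G$ lifts to a homomorphism into this group scheme over every infinitesimal neighborhood of $b_0$, and the resulting representation on $V$ is formally constant. So there is a formal frame of $V$ in which $X$ is $G$-invariant. This is an algebraic condition on the frame, and Artin approximation gives a holomorphic frame that satisfies it. Then $G\subset G_b$, and equality follows from (A2).
\end{proof}

In particular $\z$ is a flat bundle. The cocharacters of the centers span a flat real subbundle $\z_\R$, which contains a flat lattice.

Let $K\subset G$ be the stabilizer of a cscK metric on $H_{b_0}$, and let $\m=\sqrt{-1}\,{\rm Lie}\,K$. For a $K$-invariant metric $\phi$ and $\xi\in\m$ we set
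\[
h_\xi=-\frac12\frac{d}{dt}\Big|_{t=0}\exp(t\xi)^*\phi .
\]
We extend $\xi\mapsto h_\xi$ complex linearly. Then $h_{\rm id}=1$, and the $h_\xi$ are the holomorphy potentials on the fiber. For any admissible $\phi$, the same definition applies on each fiber, with $K$ the stabilizer of $\phi|_{X_b}$.

An admissible metric induces an $L^2$ metric on $V$, and hence the Hermitian metric $\langle x,y\rangle_\phi=\tr(\ad x\,\ad y^*)$ on $\s$. We call a smooth Hermitian metric on $\s$ a \emph{Cartan metric} if on each fiber it has the form $-\tr(\ad x\,\ad\theta y)$, where $\theta$ is the conjugation of a compact real form. The metrics $\langle\cdot,\cdot\rangle_\phi$ are of this type.

\begin{lemma}\label{adm}
After shrinking $U$, the following statements hold.
\begin{enumerate}
\item[(a)] There is a $K$-invariant admissible metric $\phi^\circ$ over $U$.
\item[(b)] The admissible metrics over $U$ are the metrics $\phi=\exp(-u/2)^*\phi^\circ$ with $u\in C^\infty(U,\m)$.
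\end{enumerate}
Moreover, every Cartan metric on $\s$ is induced by an admissible metric over $B$.
\end{lemma}

\begin{proof}
Extend the cscK metric on $H_{b_0}$ to a $K$-invariant metric over $U$. On $K$-invariant functions, the kernel and the cokernel of the linearized scalar curvature consist of the $h_\xi$ with $\xi$ central. As in \cite{ls}, the implicit function theorem gives a smooth $K$-invariant metric $\phi^\circ$ whose scalar curvature on each fiber is such a function. The Futaki invariant of $X_b$ vanishes by (A1), so this function is constant. This proves (a).

By uniqueness and the polar decomposition, an admissible metric has the form in (b) on each fiber, with a unique $u(b)\in\m$. The $L^2$ metrics satisfy
\begin{equation}\label{l2change}
\langle s,t\rangle_\phi=\langle e^{-u}s,t\rangle_{\phi^\circ},
\end{equation}
so $u$ is smooth. This proves (b).

On $\s$ we get
\begin{equation}\label{cartan}
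\langle x,y\rangle_\phi=\langle e^{-\ad u}x,y\rangle_{\phi^\circ},
\end{equation}
where $\langle\cdot,\cdot\rangle_{\phi^\circ}$ is constant in our frame. Every Cartan metric over $U$ has this form. The admissible metrics inducing a given one form a torsor under the sheaf of smooth sections of $\z_\R\oplus\R\cdot{\rm id}$. This sheaf is fine, so the torsor has a global section.
\end{proof}

We define complex bilinear forms on $\g_b$ by
\[
Q(\xi,\eta)=2\int_{X_b}h_\xi\,\Delta h_\eta\,\omega^m,\qquad Q'(\xi,\eta)=\int_{X_b}h_\xi h_\eta\,\omega^m .
\]
We write $S_0$ for the scalar curvature of the fibers and $v=H_b^m$ for their volume.

\begin{lemma}\label{forms}
The forms $Q$, $Q'$ and $\xi\mapsto\int_{X_b}h_\xi\omega^m$ are $G_b$-invariant. They do not depend on $\phi$, and they are constant in the frames of Lemma \ref{const}. The form $Q$ is positive definite on the traceless part of $\m$.
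\end{lemma}

\begin{proof}
The forms are $K$-invariant, hence $G$-invariant, and so they are independent of $\phi$ by Lemma \ref{adm}. Now use $\phi^\circ$ and take $\xi\in\m$. The integrals over $X_b$ of
\[
(\omega+h_\xi)^{m+1},\qquad(\omega+h_\xi)^{m+2},\qquad(\rho+\Delta h_\xi)(\omega+h_\xi)^{m+1}
\]
are $K$-equivariant characteristic numbers, so they do not depend on $b$. Up to fixed positive factors they equal $\int h_\xi\omega^m$, $Q'(\xi,\xi)$ and $S_0Q'(\xi,\xi)+Q(\xi,\xi)$. Finally, $Q(\xi,\xi)\geq 0$, with equality only if $h_\xi$ is constant, that is, if $\xi$ is a scalar.
\end{proof}

By invariance, $\s$ is $Q$-orthogonal to the center, and $Q$ is a positive multiple of the Killing form on each simple factor. Grouping the factors according to this multiple, we get a global decomposition $\s=\bigoplus_i\s_i$ into ideals such that
\begin{equation}\label{q}
Q(\xi,\eta)=\tr(q\,\ad\xi\,\ad\eta)\quad\text{on }\s,\qquad q|_{\s_i}=q_i>0 .
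\end{equation}
Each $\s_i$ is self-dual and so has degree zero. The monodromy of $\z_\R$ preserves a lattice and the inner product $Q$, so it is finite. Hence $H^0(B,\z)$ consists of parallel sections, and it is spanned by generators of $\C^*$-actions.

\section{Existence of Optimal Symplectic Connections}\label{exist}

Let $\phi$ be admissible and $\omega_j=\omega+j\omega_B$. The volume form $\omega_j^N$ is a constant multiple of $\omega^m\wedge\omega_B^n\,(1+j^{-1}\Lambda\omega_\hor+O(j^{-2}))$. Taking $-dd^c\log$ and then the trace, we recover the expansion of \cite{ds1}:
\begin{equation}\label{scal}
S(\omega_j)=S_0+j^{-1}\big(S(\omega_B)+\Theta\big)+O(j^{-2}).
\end{equation}
For $\eta\in\g_b$, let $h^0_\eta$ be $h_\eta$ minus its mean value on $X_b$, and put
\[
\MM_\phi(\eta)=\int_{X_b}\Theta\,h^0_\eta\,\omega^m .
\]
Thus $\phi$ is an optimal symplectic connection if and only if $\MM_\phi=0$.

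If $\xi\in H^0(B,\g)$, then $h_\xi$ is a holomorphy potential of $\xi$ for every $\omega_j$. Its fiberwise mean value is constant by Lemma \ref{forms}. So \eqref{scal} gives
\begin{equation}\label{futaki}
\int_X\big(S(\omega_j)-\hat S_j\big)h_\xi\,\omega_j^N=\binom Nn j^{n-1}\int_B\MM_\phi(\xi)\,\omega_B^n+O(j^{n-2}).
\end{equation}
The left side is the Futaki invariant. Therefore
\begin{equation}\label{defF}
\FF(\zeta)=\int_B\MM_\phi(\zeta)\,\omega_B^n,\qquad\zeta\in H^0(B,\z),
\end{equation}
depends neither on $\phi$ nor on $\omega_B$.

We normalize all curvature forms by the factor $\frac{\sqrt{-1}}{2\pi}$.

\begin{theorem}\label{split}
Let $\phi$ be admissible, and let $R_\phi$ be the curvature of the Cartan metric it induces.
\begin{enumerate}
\item The form $R_\phi$ takes values in $\ad\s$, and for $\eta\in\s$,
\[
\MM_\phi(\eta)=\tr\big(q\,\Lambda R_\phi\,\ad\eta\big).
\]
\item If $\zeta\in C^\infty(B,\z_\R)$ and $\phi'=\exp(-\zeta/2)^*\phi$, then for $\eta\in\z$,
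\[
\MM_{\phi'}(\eta)=\MM_\phi(\eta)+Q(\Lambda dd^c\zeta,\eta).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We compute at a point $b_0$, the origin of coordinates $b$ on $U$. Write $\phi=\exp(-u/2)^*\phi^\circ$. A holomorphic map $\gamma:U\to G$ is an automorphism of $(X_U,H)$ over $U$, and we may transport the frame and $\phi^\circ$ by it. As for normal frames of a Hermitian bundle, we can choose $\gamma$ so that
\[
u=\sum_{a,c} u_{a\bar c}\,b_a\bar b_c+O(|b|^3).
\]
Then $\phi=\phi^\circ+h_{u(b)}+O(|b|^4)$. The logarithm of the fiberwise volume form differs from that of $\phi^\circ$ by $-\Delta h_{u(b)}+O(|b|^4)$. Hence at the points of $X_{b_0}$,
\begin{equation}\label{local}
\omega=\omega^\circ+h_{dd^cu},\qquad\rho=\rho^\circ+\Delta h_{dd^cu},
\end{equation}
where the added terms are $(1,1)$-forms in the variables $b$. The two horizontal distributions therefore agree along $X_{b_0}$, and $\Theta=\Theta^\circ+2\Delta h_{\Lambda dd^cu}$ there. It follows that at $b_0$,
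\begin{equation}\label{localM}
\MM_\phi(\eta)=\MM_{\phi^\circ}(\eta)+Q(\Lambda dd^cu,\eta).
\end{equation}

The group $K$ acts holomorphically on the whole family $X_U$ and preserves $\phi^\circ$. So $\Theta^\circ$ is $K$-invariant, and $\MM_{\phi^\circ}$ is an invariant linear form on $\g$. In particular it vanishes on $\s$. By \eqref{cartan} we have $R_\phi=\ad(dd^cu)$ at $b_0$. Now (1) follows from \eqref{q} and \eqref{localM}.

Passing to $\phi'$ replaces $u$ by $u+\zeta$. The pluriharmonic part of the $2$-jet of $\zeta$ is removed by a map $\gamma$ with values in the center. This does not change $\MM_{\phi^\circ}$ on $\z$, so (2) follows from \eqref{localM}.
\end{proof}

\begin{corollary}\label{l2}
For an admissible metric $\phi$ and any $k\geq1$, the following are equivalent: $\MM_\phi$ vanishes on $\s$; $\Lambda R_\phi=0$; the mean curvature of the $L^2$ metric on $\pi_*H^k$ commutes with $\s$.
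\end{corollary}

\begin{proof}
The first two are equivalent by Theorem \ref{split}. In the normal form used above, \eqref{l2change} shows that the curvature of $\pi_*H^k$ at $b_0$ is the sum of the curvature for $\phi^\circ$ and the action of $dd^cu$. The first summand commutes with $G$, and $\ad(dd^cu)=R_\phi$.
\end{proof}

\begin{theorem}\label{existence}
Statements {\rm (1)} and {\rm (3)} of Theorem \ref{main} are equivalent. The Cartan metric of an optimal symplectic connection is Hermitian-Einstein.
\end{theorem}

\begin{proof}
If $\MM_\phi=0$, then $\FF=0$ and $\Lambda R_\phi=0$. Hence $\s$ is polystable by the theorem of Kobayashi and L\"ubke \cite{ko}.

Conversely, assume (3). By \cite{uy}, the bundle $\s$ has a Hermitian metric whose Chern connection $\nabla$ has vanishing mean curvature. The Lie bracket is a holomorphic section of ${\rm Hom}(\s\otimes\s,\s)$, so it is parallel by the Bochner formula. The holonomy group of $\nabla$ thus lies in a compact group of automorphisms of the Lie algebra $\s_b$. By Cartan's fixed point theorem it preserves a compact real form. Parallel transport of this real form gives a parallel Cartan metric, whose Chern connection is again $\nabla$. By Lemma \ref{adm} this metric is induced by an admissible $\phi$, and $\MM_\phi$ vanishes on $\s$ by Theorem \ref{split}(1).

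Write $\MM_\phi|_{\z}=Q(f,\cdot)$ with $f\in C^\infty(B,\z_\R)$. The inner product $Q$ on the flat bundle $\z_\R$ is parallel, and $\FF=0$ says that $f$ is $L^2$-orthogonal to the parallel sections. So the equation $\Lambda dd^c\zeta=-f$ has a solution $\zeta\in C^\infty(B,\z_\R)$. The metric $\phi'=\exp(-\zeta/2)^*\phi$ induces the same Cartan metric as $\phi$, and Theorem \ref{split} gives $\MM_{\phi'}=0$.
\end{proof}

\section{Degenerations of Group Type}\label{group}

We first express $W_1$ as an intersection number. Let
\[
\lambda=\pi_*\Big(K_{X/B}\cdot H^m+\frac{S_0}{m+1}H^{m+1}\Big)
\]
be the CM class. The fiber integrals of $\rho\wedge\omega^m$ and $\omega^{m+1}$ are those of $(\rho_\hor+S_0\omega_\hor)\omega^m$ and $(m+1)\omega_\hor\omega^m$. Hence
\begin{equation}\label{alpha}
\alpha=-\frac1v\int_{X/B}\rho_\hor\,\omega^m
\end{equation}
represents $\lambda/v$. Averaging \eqref{scal}, we find $\hat S_j=S_0+\sigma j^{-1}+O(j^{-2})$ with $\sigma L^n=-nL^{n-1}\cdot(K_B+\lambda/v)$.

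For a degeneration $(\XX,\HH)$, put $K_\rel=K_{\XX/B\times\PP^1}$ and $e=\HH_b^{m+1}$, where $b$ is general. We expand \eqref{df} in $j$, using $K_{\XX/\PP^1}=K_\rel+K_B$. The two terms containing $K_B$ cancel, and we obtain
\[
W_0=\binom Nn L^n\,\DF(\XX_b,\HH_b),\qquad W_1=\binom N{n-1}w,
\]
where
\begin{equation}\label{w}
w=L^{n-1}\cdot\Big(K_\rel\cdot\HH^{m+1}+\frac{S_0}{m+2}\HH^{m+2}\Big)-\frac ev\,L^{n-1}\cdot\lambda .
\end{equation}

Let $C\subset B$ be the intersection of $n-1$ general members of a very ample system $|aL|$; if $n=1$, take $C=B$. By Bertini's theorem $\XX_C$ is a degeneration of $X_C\to C$. By adjunction,
\begin{equation}\label{restrict}
w(\XX_C)=a^{n-1}w(\XX).
\end{equation}

We recall two conventions and one fact from \cite{do1,bhj}. When $\HH$ is a line bundle, $\XX$ defines a decreasing filtration of $V$. Its $\mu$-th step consists of the sections $s$ for which $\tau^{-\mu}s$ is regular along $\XX_0$, where $\tau$ is the coordinate on $\PP^1$. The product degeneration of a $\C^*$-action with generator $\xi$ is the one whose $\mu$-th step is the sum of the eigenspaces of $\xi$ with eigenvalue at least $\mu$. Finally, if the central fiber of a test configuration is smooth, then $\DF=-\int(S-\hat S)h_\xi\,\omega^N$, computed on the central fiber. By \eqref{futaki}, a product degeneration therefore has
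\begin{equation}\label{wprod}
W_0=0,\qquad w=-\frac{m+1}{n}\int_B\MM_\phi(\xi)\,\omega_B^n .
\end{equation}

We say that a decreasing $\Z$-filtration $F$ of $V$ by saturated subsheaves is of \emph{group type} if, for general $b$, it is the filtration of $V_b$ defined by a cocharacter of $G_b$. Let $U_F$ be the big open set where all steps of $F$ are subbundles. In a frame as in Lemma \ref{const}, $F$ is a holomorphic map to a flag variety. Its general values lie in finitely many orbits $G/P$, with $P$ parabolic, and these orbits are closed. So near every point of $U_F$, the filtration is defined by a holomorphic family of cocharacters.

Let $\XX^F$ be the normalization of the degeneration defined by the Rees algebra generated by $F$. It is locally a product over $U_F$. The filtration induces filtrations $F^\mu\s=\bigoplus_iF^\mu\s_i$ on $\s\subset{\rm End}\,V$. Two cocharacters defining the same filtration are conjugate, so their components in $\z$ agree. These components define a parallel section $\zeta_F\in H^0(B,\z)$.

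\begin{theorem}\label{slope}
If $F$ is of group type, then $W_0(\XX^F)=0$ and
\[
w(\XX^F)=-\frac{m+1}n\FF(\zeta_F)-(m+1)\sum_iq_i\sum_{\mu\in\Z}\deg F^\mu\s_i ,
\]
where $\deg$ is the degree with respect to $L$.
\end{theorem}

\begin{proof}
The general fiber is a product test configuration of a cscK manifold, so $W_0=0$. By \eqref{restrict} and \eqref{wprod}, all terms in the formula are multiplied by $a^{n-1}$ under restriction to a general curve $C\subset U_F$. So we may assume $n=1$.

The central fiber $Y\to B$ of $\XX^F$ is then locally isomorphic to $X\to B$, and it satisfies (A1) and (A2). Its bundle of semisimple Lie algebras is $\gr\s=\bigoplus_\mu\gr^\mu\s$, with the same constants $q_i$. It carries a $\C^*$-action with generator $\xi=\xi_\s+\zeta_F+c\cdot{\rm id}$, where $\ad\xi_\s=\mu$ on $\gr^\mu\s$. The Donaldson-Futaki invariant depends only on the central fiber and its action. So for an admissible metric $\psi$ on $Y$,
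\[
w(\XX^F)=-(m+1)\int_B\big(\MM_\psi(\zeta_F)+\MM_\psi(\xi_\s)\big)\,\omega_B .
\]
A multiple of $\zeta_F$ acts on the entire smooth family $\XX^F\to\PP^1$, so its Futaki invariants on $Y$ and on $X$ agree. The first integral is therefore $\FF(\zeta_F)$. By Theorem \ref{split}(1) and Chern-Weil theory, the second one is
\[
\int_B\tr(q\,R_\psi\,\ad\xi_\s)=\sum_iq_i\sum_\mu\mu\deg\gr^\mu\s_i=\sum_iq_i\sum_\mu\deg F^\mu\s_i .
\]
The last step is summation by parts, using $\deg\s_i=0$.
\end{proof}

The next lemma uses the Harder-Narasimhan and socle reductions of principal bundles, due to Atiyah-Bott \cite{ab} and Anchouche-Biswas \cite{anb}. We include the argument because the structure group of $\s$ may be disconnected.

\begin{lemma}\label{destab}
Suppose that $\s$ is not polystable. Then there is a filtration $F$ of group type, defined by cocharacters of the derived groups, with the following property.
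\begin{enumerate}
\item[(a)] If $\s$ is not semistable, then $\sum_iq_i\sum_\mu\deg F^\mu\s_i>0$.
\item[(b)] If $\s$ is semistable, then all $F^\mu\s_i$ have degree zero, and $F^0\s$ has no holomorphic complement in $\s$ over any big open set.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with a general observation. Suppose that the generic fiber of $\s$ has a $\Q$-filtration with
\begin{equation}\label{lie}
[F^t,F^{t'}]\subset F^{t+t'},\qquad(F^t)^\perp=F^{>-t},
\end{equation}
where $\perp$ refers to the Killing form. Then the associated graded Lie algebra has nondegenerate Killing form, so its grading derivation is inner. Thus some $x\in F^0$ acts on each $\gr^t$ as the scalar $t$. It follows that $\ad x$ is diagonalizable with rational eigenvalues and defines the filtration. A positive multiple of $x$ generates a cocharacter of the derived group. This gives a filtration of $V$ of group type, which induces the given one on $\s$ up to rescaling the index.

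We use that tensor products of semistable sheaves are semistable, and that those of polystable sheaves are polystable, modulo codimension two \cite{bs}.

(a) The Harder-Narasimhan filtration of $\s$, indexed by the slopes, satisfies \eqref{lie}. Moreover $\sum_t t\deg\gr^t\s_i=\sum_tt^2\,{\rm rk}\gr^t\s_i$ is nonnegative for every $i$, and positive for some $i$.

(b) We work in the abelian tensor category of semistable sheaves of degree zero modulo codimension two. Let $\mathfrak a\ne\s$ be the socle of $\s$, that is, its largest polystable subobject. It is a subalgebra, since $\mathfrak a\otimes\mathfrak a$ is polystable. The subobject $\mathfrak a^\perp$ is nonzero and so meets the socle. Hence $\mathfrak n_0=\mathfrak a\cap\mathfrak a^\perp$ is a nonzero ideal of $\mathfrak a$.

For $k\geq2$, the gradient of the polynomial $\tr(\ad x)^k$ defines a morphism ${\rm Sym}^{k-1}\mathfrak a\to\s$. Its source is polystable, so its image lies in $\mathfrak a$. Pairing with $x\in\mathfrak n_0$ gives $\tr(\ad x)^k=0$. Thus $\mathfrak n_0$ consists of nilpotent elements.

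Define inductively $\mathfrak p_r$ as the normalizer of $\mathfrak n_r$, and $\mathfrak n_{r+1}=\mathfrak p_r\cap\mathfrak p_r^\perp$. At the generic point, $\mathfrak n_{r+1}$ is the Lie algebra of the unipotent radical of $\mathfrak p_r$. Both sequences increase. By \cite{bt} they stabilize at a proper parabolic subalgebra $\mathfrak p\supset\mathfrak a$ and its nilradical $\mathfrak n$. Put
\[
F^1=\mathfrak n,\qquad F^{\mu+1}=[\mathfrak n,F^\mu]\ \ (\mu\geq1),\qquad F^{-\mu}=(F^{\mu+1})^\perp\ \ (\mu\geq0).
\]
This is the standard filtration of the parabolic $\mathfrak p=F^0$, and it satisfies \eqref{lie}. All these sheaves are obtained from kernels and images within our category, so they have degree zero, and so do their direct summands. A complement of $\mathfrak p$ would be a nonzero subobject of $\s$ that does not meet the socle, which is impossible.
\end{proof}

\begin{corollary}\label{twothree}
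Statement {\rm (2)} of Theorem \ref{main} implies statement {\rm (3)}.
\end{corollary}

\begin{proof}
Apply semistability and \eqref{wprod} to the $\C^*$-actions generated by $\pm\zeta$, with $\zeta\in H^0(B,\z)$. This gives $\FF=0$. Suppose that $\s$ is not polystable, and let $F$ be as in Lemma \ref{destab}. In case (a), Theorem \ref{slope} gives $W_0=0$ and $W_1<0$, a contradiction. In case (b) it gives $W_0=W_1=0$, so $\XX^F$ is a product over a big open set. The corresponding $\C^*$-action splits the filtration of $\s$ there, which is again a contradiction.
\end{proof}

\section{Polystability}\label{poly}

We now consider arbitrary degenerations. A cscK manifold is K-polystable \cite{bdl}: its normal ample test configurations have $\DF\geq0$, with equality only for products. Hence $W_0\geq0$. If $W_0=0$, then $\XX_b$ is a product for general $b$. In that case exactly one component of $\XX_0$ dominates $B$, and it has multiplicity one. The problem is to control the other components.

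\begin{theorem}\label{strict}
Let $B$ be a curve, and suppose that the fibration admits an optimal symplectic connection. Let $(\XX,\HH)$ be a degeneration with $W_0=0$, and let $E_1,\dots,E_r$ be the components of $\XX_0$ that do not dominate $B$. Then
\[
w(\XX)\geq\frac13\sum_{i=1}^r\HH^{m+1}\cdot E_i .
\]
In particular $w(\XX)\geq0$, and the inequality is strict if $r>0$.
\end{theorem}

\begin{proof}
Over a curve, $\Theta\,\omega_B=\rho_\hor+\Delta\omega_\hor$. So the equation does not involve $\omega_B$, and its solutions pull back to solutions under finite covers of $B$. Let $\phi$ be a solution.

We first show that $w\geq0$ under the additional assumption
\begin{equation}\label{neg}
\deg(K_B+\lambda/v)>0 .
\end{equation}
This step follows the method of \cite{ds2}. By \eqref{neg} and the Aubin-Yau theorem, we can choose $\omega_B\in c_1(L)$ with ${\rm Ric}(\omega_B)-\alpha=\sigma\omega_B$, where $\sigma<0$ and $\alpha$ is given by \eqref{alpha}. Then $S(\omega_B)+\Theta-\sigma$ has mean zero on each fiber. Since $\MM_\phi=0$, it is orthogonal to all holomorphy potentials of the fiber.

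These potentials form the kernel of the fiberwise Lichnerowicz operator $\mathcal D^*\mathcal D$, and this kernel has constant dimension. So there is $f\in C^\infty(X,\R)$ with $\mathcal D^*\mathcal Df=S(\omega_B)+\Theta-\sigma$. At a cscK metric, the linearization of the scalar curvature is $-\mathcal D^*\mathcal D$. By \eqref{scal}, the metrics $\omega'_j=\omega_j+j^{-1}dd^cf$ satisfy
\[
S(\omega_j')=\hat S_j+O(j^{-2}).
\]

Donaldson's lower bound for the Calabi functional \cite{do2} states that
\[
\DF_j\geq-c_N\,\|S(\omega'_j)-\hat S_j\|_{L^2}\,\|(\XX,\HH_j)\|_2 .
\]
Here $c_N>0$ depends only on the dimension, and $\|(\XX,\HH_j)\|_2^2$ is the volume times the variance of the limiting distribution of normalized weights. The volume is $O(j)$. The normalized weights are bounded independently of $j$, because $\C^*$ acts trivially on $B$ and $L$. Hence $\DF_j\geq-O(j^{-1})$. As $\DF_j=w+O(j^{-1})$, we conclude that $w\geq0$.

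Now we treat the general case. Choose a reduced divisor $D\subset B$ which contains the images of all $E_i$ and has large degree divisible by $3$. Let $B'\to B$ be a cyclic triple cover totally ramified over $D$. We have $\deg K_{B'}=3\deg K_B+2\deg D$, while $\deg\lambda$ is multiplied by $3$. So \eqref{neg} holds for the fibration pulled back to $B'$.

Let $\kappa:B'\times\PP^1\to B\times\PP^1$ be the product of this cover with the map $\tau\mapsto\tau^3$. Let $p:\XX'\to\XX$ be the normalized base change by $\kappa$, and put $\HH'=p^*\HH$. Then $p$ has degree $9$, and $(\XX',\HH')$ is a degeneration over $B'$ with $W_0=0$. By the first step, $w(\XX')\geq0$.

We compare the relative canonical divisors. The map $\XX\to B\times\PP^1$ is smooth at the generic point of every prime divisor other than the $E_i$. So $K'_\rel-p^*K_\rel$ is supported over $\bigcup E_i$. Let $E'$ be a prime divisor over $E_i$, with ramification index $\ell$. Let $a_i,b_i\geq1$ be the multiplicities of $E_i$ in the pullbacks of $D\times\PP^1$ and $B\times\{0\}$. The ramification divisor of $\kappa$ is $\frac23\kappa^*(D\times\PP^1+B\times\{0,\infty\})$. Hence the coefficient of $E'$ in $K'_\rel-p^*K_\rel$ is
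\[
\ell-1-\frac23\,\ell\,(a_i+b_i)\leq-\frac \ell3 .
\]
Thus $p^*(K_\rel-\frac13\sum E_i)-K'_\rel$ is effective. It is supported in fibers over points of $B'\times\PP^1$, where $\HH'$ is ample. The terms $\HH^{m+2}$ and $e\deg\lambda$ in \eqref{w} are both multiplied by $9$. Therefore
\[
0\leq w(\XX')\leq9\Big(w(\XX)-\frac13\sum_i\HH^{m+1}\cdot E_i\Big).
\]
Each $\HH^{m+1}\cdot E_i$ is positive, and the theorem follows.
\end{proof}

Now we can prove Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{existence} and Corollary \ref{twothree}, it remains to show that (1) and (3) together imply (2). Let $(\XX,\HH)$ be a degeneration. We have seen that $W_0\geq0$, so assume $W_0=0$.

Let $C$ be a general complete intersection curve of sufficiently large degree. By the theorem of Mehta and Ramanathan \cite{mr}, $\s|_C$ is polystable. The map $\pi_1(C)\to\pi_1(B)$ is surjective, so $H^0(C,\z)=H^0(B,\z)$. By \eqref{restrict} and \eqref{wprod}, the form $\FF$ of $X_C$ vanishes. Thus $X_C\to C$ admits an optimal symplectic connection, by Theorem \ref{existence}. Now Theorem \ref{strict} and \eqref{restrict} give $W_1\geq0$.

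Suppose that $W_1=0$. A component of $\XX_0$ whose image in $B$ is a divisor would produce a component $E_i$ for $\XX_C$. By Theorem \ref{strict} there is no such component. Hence $\XX_0$ is irreducible over a big open set $U$.

Replacing $H$ by a power, we may assume that $\HH$ is a line bundle whose algebra of relative sections is generated in degree one. Let $F$ be the saturation of the filtration of $V$ defined by $\XX$. Since $\XX_b$ is a product for general $b$, the filtration $F$ is of group type, and $\XX$ agrees with $\XX^F$ over a dense open subset of $B$. Shrink $U$ so that $U\subset U_F$. Over $U$ both central fibers are irreducible, so $\XX\dashrightarrow\XX^F$ is an isomorphism in codimension one that identifies the polarizations. Both varieties are normal and both polarizations are relatively ample. Therefore $\XX\cong\XX^F$ over $U$, and $w(\XX^F)=0$ by \eqref{restrict}.

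Since $\FF=0$, Theorem \ref{slope} gives $\sum_iq_i\sum_\mu\deg F^\mu\s_i=0$. Each degree is nonpositive by semistability, so all of them vanish. Let $\phi$ be an optimal symplectic connection. Its Cartan metric is Hermitian-Einstein, so the saturated subsheaves $F^\mu\s$ of degree zero are parallel subbundles \cite[Chapter V]{ko}.

For $b\in U$, the stabilizer of $\phi|_{X_b}$ acts transitively on each flag variety of $G_b$. So $F_b$ is defined by a cocharacter whose generator $\xi(b)$ is self-adjoint. The operator $\ad\xi(b)$ acts as $\mu$ on the orthogonal complement of $F^{\mu+1}\s_b$ in $F^\mu\s_b$. Hence $\ad\xi$ is parallel, and the $\s$-component of $\xi$ is holomorphic. The central component of $\xi$ is locally constant. Thus $\xi$ is a holomorphic section of $\g$ over $U$, and it extends to $B$ by Hartogs' theorem. It generates a $\C^*$-action on $(X,H)$ whose filtration is $F$. So $\XX$ is a product over $U$, which proves (2).
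\end{proof}

\section{Constant Scalar Curvature Metrics on the Total Space}

We use the following theorem of Dervan and Sektnan \cite{ds1}. Suppose that $S(\omega_B)-\Lambda\alpha$ is constant, that there is an optimal symplectic connection with respect to $\omega_B$, and that $B$ and $(X,H)$ have discrete automorphism groups. Then $c_1(H+jL)$ contains a cscK metric for all large $j$. Here $\alpha$ is the form \eqref{alpha}. It is a positive multiple of the Weil-Petersson form, and so it is semipositive \cite{fs}.

\begin{proof}[Proof of Theorem \ref{total}]
Every holomorphic vector field on $X$ descends to $B$, and so it is vertical. Since $H^0(B,\s\oplus\z)=0$, the automorphism groups of $(X,H)$ and $(X,H+jL)$ are discrete. Also $\FF=0$ trivially.

Suppose that $\s$ is polystable. Condition \eqref{neg} holds, so there is $\omega_B\in c_1(L)$ with $S(\omega_B)-\Lambda\alpha$ constant. Theorem \ref{main} provides an optimal symplectic connection, and the theorem quoted above applies.

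Suppose that $\s$ is not polystable, and let $F$ be as in Lemma \ref{destab}. In case (a), the degeneration $\XX^F$ has $\DF_j<0$ for all large $j$. So there is no cscK metric for such $j$.

In case (b) we have $w=0$, and we claim that $\DF_j=0$ for every large $j$. Let $Y$, $\xi$ and $\psi$ be as in the proof of Theorem \ref{slope}. Now $\xi$ is a section of $\gr\s$, so $h_\xi$ has mean zero on the fibers and $e=0$. Since also $W_0=0$, formulas \eqref{df} and \eqref{w} give
\[
\DF_j=w+\frac{\hat S_j-S_0}{m+2}\,\HH^{m+2},
\qquad
\HH^{m+2}=(m+2)\int_Yh_\xi\,(dd^c\psi)^{m+1}.
\]
We compute the fiber integral using \eqref{local}. The horizontal part of $\omega^\circ$ is $K$-invariant, so it is orthogonal to $h_\xi$. What remains is $(m+1)Q'(dd^cu,\xi)$. By Lemma \ref{forms} this equals $(m+1)\tr(q'R_\psi\ad\xi)$, where $q'$ is a constant scalar on each simple factor.

The integral of this form over $B$ is a linear combination of degrees of direct summands of the bundles $\gr^\mu\s$. These bundles are semistable of degree zero, so all these degrees vanish. Hence $\HH^{m+2}=0$, and the claim follows.

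The test configuration $\XX^F$ is normal and nontrivial. It is not a product, because the automorphism group of $(X,H+jL)$ is discrete. So $(X,H+jL)$ is not K-polystable, and by \cite{bdl} it admits no cscK metric.
\end{proof}

\end{document}
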